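\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\1{{\mathbf 1}}
\def\Ad{{\rm Ad}}
\def\Aut{{\rm Aut}}
\def\Out{{\rm Out}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\N{{\mathbb N}}
\def\P{{\mathbb P}}
\def\U{{\rm U}}
\def\tr{{\rm tr}}
\def\Pos{{\mathcal P}}
\def\W{{\mathcal W}}
\def\T{{\mathcal T}}
\def\g{{\mathbf g}}
\def\epsilon{{\varepsilon}}

\title[Invariant traces on free groups]{Invariant traces on free groups and\\ random elements of compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Evaluating a word on independent Haar distributed elements of a compact group, and taking the expected trace in a unitary representation, defines an automorphism-invariant positive definite function on a free group. We show that, in every rank $r\geq 2$, finite or infinite, the closed convex hull of these functions is not the whole set of normalised invariant positive definite functions, whose study was proposed by Collins, Magee and Puder. The reason is an inequality, uniform over all compact groups, which can be seen as a metric form of the restricted Burnside theorem. It implies that a variety of groups of finite exponent can be approximated by random elements of compact groups if and only if it is locally finite.

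In infinite rank, we then prove that the extremal invariant functions which do not vanish on the commutator of two generators are exactly those which come from irreducible representations of compact groups. We deduce that the automorphism-invariant versions of the Connes and Aldous--Lyons approximation properties both fail.
\end{abstract}

\maketitle

{\small \tableofcontents}

\section*{Introduction}

\subsection{Word traces}
Let $r$ be an integer not smaller than $2$, or $\infty$, and let $F_r$ be the free group with basis $x_1,x_2,\ldots$. By a \emph{trace} on $F_r$ we mean a positive definite function which is invariant by conjugation and equal to $1$ at the unit element. The traces which are invariant under all the automorphisms of $F_r$ form a convex set $\Pos_r$, compact for the topology of pointwise convergence.

Compact groups are a rich source of such functions. Let $G$ be a compact group, $\pi$ a finite-dimensional continuous unitary representation of $G$, and $\g=(g_1,g_2,\ldots)$ a family of $r$ independent elements of $G$ distributed according to the Haar measure. Writing $\tr$ for the normalised trace of a matrix, set
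\[\tau_{G,\pi}(w)=\E\left[\tr\,\pi(w(\g))\right],\qquad w\in F_r.\]
Nielsen moves preserve the distribution of $\g$, so that $\tau_{G,\pi}$ belongs to $\Pos_r$. We call it a \emph{word trace}. These functions are the Fourier coefficients of the word measures, and they know a great deal about words. For example, they detect primitive elements \cite{PP} and they determine the stable commutator length \cite{MP}. We denote by $\W_r\subset\Pos_r$ the closed convex hull of the set of all word traces.

In \cite{CMP}, B. Collins, M. Magee and D. Puder raised the problem of understanding $\Pos_r$ and the place which the word traces occupy in it. They also pointed out a second family of examples, namely the indicator functions $\1_\Lambda$ of the characteristic subgroups $\Lambda$ of $F_r$. The simplest of these lie in $\W_r$. Thus, the regular trace $\1_{\{1\}}$ is the limit of the word traces of the unitary groups $\U(d)$ as $d$ tends to infinity. The basic question is whether this is a general fact.

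\begin{center}
\emph{Is every automorphism-invariant trace a limit of mixtures of word traces?\\ In other words, does the equality $\W_r=\Pos_r$ hold?}
\end{center}

We answer this question, in the negative, for every $r$.

\subsection{The Burnside obstruction}
Let $F_r^n$ be the subgroup generated by all $n$-th powers. For $n$ odd and large, the Burnside group $F_r/F_r^n$ is infinite, although, if $r$ is finite, it has a largest finite quotient. There are thus words $w\notin F_r^n$ which vanish identically on every finite group of exponent $n$.

Our first main result (Theorem \ref{main}) says that this implication between laws survives when the laws hold only approximately and on average. We find a finite set $R\subset F_r^n$ and, for each such $w$, a constant $C$, such that
\begin{equation}\label{ineq intro}
1-\Re\,\tau(w)\leq C\sum_{u\in R}\sqrt{1-\Re\,\tau(u)}
\end{equation}
for all $\tau\in\W_r$. The constant depends neither on the compact group nor on the representation. The function $\1_{F_r^n}$ violates \eqref{ineq intro}, and therefore lies in $\Pos_r\setminus\W_r$. More precisely, we determine which varieties of finite exponent can be reached by word traces: they are the locally finite ones (Corollary \ref{varieties}).

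\subsection{The commutator}
In infinite rank, a single word tells how much of an invariant trace is produced directly by compact groups. Our second main result (Theorem \ref{second}) is a theorem of de Finetti type. Every element of $\Pos_\infty$ is a convex combination of a mixture of word traces and of an invariant trace which vanishes on $[x_1,x_2]$. In particular, the value on $[x_1,x_2]$ of an extreme point of $\Pos_\infty$ is either $0$ or the inverse of the square of an integer, and in the second case this extreme point is a word trace.

We do not classify the extreme points which vanish on $[x_1,x_2]$. What the first main result shows is that they cannot all be obtained from the others by passing to the limit.

\subsection{Approximations of groups and probabilistic laws}
Without the requirement of invariance under automorphisms, it is known that some traces on free groups are not limits of finite-dimensional ones \cite{JNVWY}, and that some invariant random subgroups are not limits of random subgroups of finite index \cite{BCLV,BCV}. These examples are not invariant under automorphisms, and we make no use of them. Our obstruction is of a different kind. It concerns approximations by \emph{uniformly distributed} elements, and says nothing on whether the Burnside group is sofic or hyperlinear.

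The closest earlier work is that of N. Nikolov, J. Schneider and A. Thom \cite{NST}. They proved that no non-trivial finitely generated perfect group can be approximated by finite solvable groups with bi-invariant metrics. The idea of applying the bounded generation theorems of Nikolov and Segal \cite{NS} to invariant length functions is theirs. On the probabilistic side, A. Mann and C. Mart\'\i nez \cite{MM} used the restricted Burnside theorem to show that a finite group with a given number of generators, in which almost all elements satisfy $x^n=1$ exactly, has exponent dividing $n$.

What prevents the method of \cite{NST} from applying to all finite groups is the possible presence of large simple quotients, in which given relators may have very small conjugacy classes. This is where we use randomness. Once the subgroup generated by $\g$ is fixed, we are free to draw several independent generating tuples of this subgroup, and all of them make the relators short. A theorem of M. Larsen and A. Shalev \cite{LaS} then allows us to control all the simple quotients simultaneously, by a union bound of the kind which is customary in the study of random generation \cite{Mann}. This part of the proof depends on the classification of finite simple groups.

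\subsection{Structure of the paper}
There are two parts. In the first, we state the inequality \eqref{ineq intro} and draw its consequences (Section \ref{sec statement}), prove it for finite groups and arbitrary invariant length functions (Section \ref{sec finite}), and extend it to compact groups (Section \ref{sec compact}). The second part deals with the free group of infinite rank. Section \ref{sec infinite} contains the decomposition theorem, and Section \ref{sec equivariant} combines it with the first part.

\part{An inequality satisfied by the word traces}

In this part, we fix a finite $r\geq 2$ and an integer $n\geq 1$, and we write $F=F_r$. For any group $H$, we denote by $H'$ its derived subgroup and by $H^n$ the subgroup generated by its $n$-th powers. Our conventions are $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. Simple groups are always non-abelian.

\section{Burnside groups and word traces}\label{sec statement}

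In this section, we recall what we need about Burnside groups, state the first main result, and explain why it answers the question asked in the introduction.

\subsection{The two Burnside problems}
Let $N$ be the intersection of the normal subgroups of finite index of $F$ which contain $F^n$. By Zelmanov's solution of the restricted Burnside problem \cite{Z1,Z2}, the index
\[b=|F:N|\]
is finite. Hence $N$ is a free group of finite rank, which we denote by $d$. On the other hand, by the theorem of Novikov and Adian \cite{Adian}, the group $F/F^n$ is infinite when $n$ is odd and $n\geq 665$. For these values of $n$, we thus have $N\neq F^n$.

\begin{lemma}\label{choice R}
For every $B\geq 1$, there exists a finite subset $R$ of $F^n$, containing $x_1^n$, with the following properties.\\
\indent 1. $N=N'\langle R\rangle$.\\
\indent 2. A homomorphism from $N$ to a group of order at most $B$ which is trivial on $R$ is trivial.
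\end{lemma}

\begin{proof}
A subgroup of finite index of $N$ which contains $F^n$ has a normal core in $F$ which is of finite index and contains $F^n$, hence $N$. Thus, $N/F^n$ has no non-trivial finite quotient. In particular, the finitely generated abelian group $N/N'F^n$ is trivial, and finitely many elements of $F^n$ generate $N$ modulo $N'$. Moreover, up to isomorphism of the target, there are finitely many non-trivial homomorphisms from $N$ to groups of order at most $B$. For each of them, we add to $R$ an element of $F^n$ which is not in its kernel.
\end{proof}

\subsection{First main result}

\begin{theorem}\label{main}
There exists a finite subset $R$ of $F^n$ with the following property. For each $w\in N$, there is a constant $C$ such that
\begin{equation}\label{main ineq}
1-\Re\,\tau(w)\leq C\sum_{u\in R}\sqrt{1-\Re\,\tau(u)}\qquad\mbox{for all } \tau\in\W_r.
\end{equation}
\end{theorem}

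The proof occupies Sections \ref{sec finite} and \ref{sec compact}. Let us first give two consequences.

\begin{corollary}\label{strict}
Let $n\geq 665$ be odd. For every $s\in\{2,3,\ldots,\infty\}$, the indicator function of $F_s^n$ belongs to $\Pos_s$ and not to $\W_s$. In particular, $\W_s\neq\Pos_s$.
\end{corollary}

\begin{proof}
The indicator function of a characteristic subgroup is an invariant trace. Restriction to $F_2$ maps $\W_s$ into $\W_2$, and $F_s^n\cap F_2=F_2^n$ because $F_2$ is a retract of $F_s$. We may thus assume that $s=2$. For $w\in N\setminus F^n$ and $\tau=\1_{F^n}$, the left-hand side of \eqref{main ineq} equals $1$ and the right-hand side equals $0$.
\end{proof}

\begin{corollary}\label{varieties}
Let $\Lambda\subset F_\infty$ be the group of laws of a variety of groups of finite exponent. Then $\1_\Lambda$ belongs to $\W_\infty$ if and only if the variety is locally finite.
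\end{corollary}

\begin{proof}
Let $n$ be the exponent. If $\1_\Lambda\in\W_\infty$, then for every finite $r$, Theorem \ref{main} shows that $\Lambda\cap F_r$ contains $N$, so that it has finite index in $F_r$.

Conversely, assume that $Q_k=F_k/(\Lambda\cap F_k)$ is finite for all $k$. For $w\in F_k$, the probability $p_k(w)$ that $w$ vanishes on uniform random elements of $Q_k$ is equal to $1$ if $w\in\Lambda$, and smaller than $1$ otherwise. The word trace of the regular representation of the direct power $Q_k^m$ takes on $w$ the value $p_k(w)^m$. It suffices to let $m$, and then $k$, tend to infinity.
\end{proof}

\section{Finite groups}\label{sec finite}

A \emph{length} on a group $G$ is a function $\ell:G\to[0,\infty)$ such that, for all $g,h\in G$,
\[\ell(1)=0,\qquad \ell(g^{-1})=\ell(g^h)=\ell(g),\qquad \ell(gh)\leq\ell(g)+\ell(h).\]
The aim of this section is to prove the following form of Theorem \ref{main}, in which no representation is involved.

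\begin{proposition}\label{finite}
There exists a finite subset $R$ of $F^n$, containing $x_1^n$, with the following property. For each $w\in N$, there is a constant $C$ such that, for every finite group $G$ and every length $\ell$ on $G$,
\begin{equation}\label{finite ineq}
\E[\ell(w(\g))]\leq C\sum_{u\in R}\E[\ell(u(\g))],
\end{equation}
where $\g$ is uniformly distributed in $G^r$.
\end{proposition}

We start by listing the results which we borrow. We then give a deterministic criterion for a set to generate a derived subgroup boundedly, and finally check that random values of the relators satisfy this criterion.

\subsection{Results on finite groups}\label{borrowed}
A group is \emph{almost simple} if it lies between a simple group $S$ and $\Aut(S)$. Its socle $S$ then has trivial centraliser. For a finite group $K$, let $\T(K)$ be the set of normal subgroups $T$ such that $K/T$ is almost simple, and let $K_0$ be their intersection. If $\T(K)$ is empty, for instance if $K$ is solvable, then $K_0=K$.

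\begin{theorem}[Nikolov and Segal, {\cite[Theorems 1.1 and 1.2]{NS}}]\label{NS}
There is a function $f$ with the following property. Let $K$ be a finite group generated by at most $d$ elements, and $Y$ a subset of $K$ with at most $s$ elements.\\
\indent 1. If $K=K'\langle Y\rangle=K_0\langle Y\rangle$, then $K$ is generated by at most $f(d,s)$ conjugates of elements of $Y$.\\
\indent 2. If $K=\langle Y\rangle$, then every element of $K'$ is a product of at most $f(d,s)$ commutators $[k,y]$, with $k\in K$ and $y\in Y\cup Y^{-1}$.
\end{theorem}

\begin{theorem}[Larsen and Shalev, {\cite[Theorem 1.8]{LaS}}, for the word $x^n$]\label{LS}
There is $\epsilon>0$, depending only on $n$, such that the following holds for every simple group $S$ whose order is large enough in terms of $n$. If $k\geq1$ and $S^k\leq L\leq\Aut(S^k)$, then every element of $L$ has at most $|L|\,|S|^{-k\epsilon}$ roots of order $n$ in $L$, that is, preimages under $x\mapsto x^n$.
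\end{theorem}

\begin{theorem}[Detomi and Lucchini, \cite{DL}]\label{DL}
Let $L$ be a finite group generated by $r$ elements, with a unique minimal normal subgroup $M$, which is non-abelian. Among the $r$-tuples which generate $L$ modulo $M$, at least one half generate $L$. In particular, $L$ has at least $\frac12|M|^r$ generating $r$-tuples.
\end{theorem}

We shall also use a lemma of Gasch\"utz \cite{Ga}: if $H$ is a finite group generated by $r$ elements, then the image of a uniform generating $r$-tuple of $H$ in a quotient $L$ of $H$ is a uniform generating $r$-tuple of $L$.

Finally, we need four standard facts on a finite simple group $S$. The \emph{rank} of $S$ is its untwisted Lie rank if it is of Lie type, its degree if it is alternating, and $0$ if it is sporadic.\\

\indent ${\rm S}_1$. The group $S$ is generated by two elements, so that $|\Aut(S)|\leq|S|^2$. The group $\Out(S)$ is solvable, and its order is $|S|^{o(1)}$ as $|S|\to\infty$. There are at most two simple groups of each order.\\
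\indent ${\rm S}_2$. The number $k(S)$ of conjugacy classes of $S$ is $|S|^{o(1)}$ as the rank tends to infinity. Indeed, it is at most $2^m$ for the alternating group of degree $m$, and at most $(6q)^m$ for a group of Lie type of rank $m$ over the field with $q$ elements \cite{LP}.\\
\indent ${\rm S}_3$. A proper subgroup of $S$ has index at least $|S|^{c}$, where $c>0$ depends only on the rank (see \cite[Section 1.3.2]{NS}).\\
\indent ${\rm S}_4$. There is an absolute integer $c_0$ such that, if $X\subset S$ is invariant by conjugation and $|X|^j\geq|S|$, then every element of $S$ is a product of $c_0j$ elements of $X$ (Liebeck and Shalev \cite{LiS}).\\

For $\delta>0$, let us say that an automorphism $\alpha$ of $S$ is \emph{$\delta$-large} if its group of fixed points satisfies $|S:C_S(\alpha)|\geq|S|^\delta$.

\begin{lemma}\label{few small}
For every $\eta>0$, there exists $\delta>0$ such that, for all sufficiently large simple groups $S$, at most $|S|^\eta$ automorphisms of $S$ fail to be $\delta$-large.
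\end{lemma}

\begin{proof}
By ${\rm S}_2$, there is $m_0$ such that $k(S)\leq|S|^{\eta/3}$ whenever the rank is at least $m_0$. By ${\rm S}_3$, we can choose $\delta\leq\eta/3$ such that, in rank smaller than $m_0$, every non-trivial automorphism is $\delta$-large.

Assume that the rank is at least $m_0$, and let $S$ act by conjugation on one of its cosets in $\Aut(S)$. The set of fixed points of $s\in S$ is empty or a coset of $C_S(s)$. The number of orbits is thus at most $\frac{1}{|S|}\sum_{s}|C_S(s)|=k(S)$. An automorphism which is not $\delta$-large has an orbit of size less than $|S|^\delta$. There are therefore at most $|\Out(S)|\,k(S)\,|S|^\delta$ such automorphisms, and we conclude by ${\rm S}_1$.
\end{proof}

\subsection{A covering criterion}
Let $K$ be a finite group and write $\T=\T(K)$. For $T\in\T$, let $S_T$ be the socle of $K/T$, on which $K$ acts by conjugation. Let $P$ be the last term of the derived series of $K$.

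\begin{lemma}\label{product}
The natural map induces an isomorphism $P/(P\cap K_0)\simeq\prod_{T\in\T}S_T$.
\end{lemma}

\begin{proof}
Since $\Out(S_T)$ is solvable, the image of $P$ in $K/T$ is $S_T$. Since $S_T$ has trivial centraliser in $K/T$, we have $T=\{k\in K:[P,k]\subset P\cap T\}$. The subgroups $P\cap T$ are therefore pairwise distinct normal subgroups of $P$ with non-abelian simple quotients. It follows that $P$ maps onto the product of these quotients.
\end{proof}

\begin{proposition}\label{criterion}
Let $K$ be a finite group generated by at most $d$ elements. Let $Y$ be a subset of $K$ with at most $s$ elements, and let $\delta>0$. Assume that\\
\indent 1. $K=K'\langle Y\rangle$,\\
\indent 2. for each $T\in\T(K)$, some element of $Y$ acts on $S_T$ as a $\delta$-large automorphism.\\
Then every element of $K'$ is a product of at most $C(d,s,\delta)$ conjugates of elements of $Y\cup Y^{-1}$.
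\end{proposition}

\begin{proof}
In this proof, a number is said to be bounded if it is bounded in terms of $d$, $s$ and $\delta$. An element is said to be \emph{short} if it is a product of a bounded number of conjugates of elements of $Y\cup Y^{-1}$.

Let us first prove that every $p\in P$ is congruent modulo $K_0$ to a short element. For each $T\in\T$, choose $y_T\in Y$ as in the second assumption. The map $a\mapsto a^{-1}a^{y_T}$ takes on $S_T$ exactly $|S_T:C_{S_T}(y_T)|\geq|S_T|^\delta$ values. Set $e=c_0\lceil1/\delta\rceil$. By ${\rm S}_4$, the image of $p$ in $S_T$ can be written as
\[\prod_{j=1}^{e}\left(a_{T,j}^{-1}a_{T,j}^{y_T}\right)^{b_{T,j}},\qquad a_{T,j},b_{T,j}\in S_T.\]
For each $y\in Y$ and each $j$, Lemma \ref{product} provides us with elements $p_{y,j}$ and $q_{y,j}$ of $P$ whose images in $S_T$ are $a_{T,j}$ and $b_{T,j}$ if $y_T=y$, and are trivial otherwise. Then
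\[p\equiv\prod_{y\in Y}\prod_{j=1}^{e}[p_{y,j},y]^{q_{y,j}}\quad\mbox{modulo }K_0,\]
and the right-hand side is a product of at most $2es$ conjugates of elements of $Y\cup Y^{-1}$.

The group $K/P$ is solvable. By the first assumption and the first assertion of Theorem \ref{NS}, it is generated by the image of a set $Y_1$ which consists of a bounded number of conjugates of elements of $Y$. Let $k_1,\ldots,k_d$ generate $K$, and write $k_i\in p_i\langle Y_1\rangle$ with $p_i\in P$. Let $z_i$ be a short element congruent to $p_i$ modulo $K_0$. The set $Z=Y\cup Y_1\cup\{z_1,\ldots,z_d\}$ has bounded cardinality, consists of short elements, and satisfies
\[K=K'\langle Z\rangle=K_0\langle Z\rangle.\]
By the first assertion of Theorem \ref{NS} again, $K$ is generated by a bounded number of short elements. The commutator of any element with a short element is short. Hence, by the second assertion of the same theorem, every element of $K'$ is short.
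\end{proof}

\subsection{Random generating tuples}
We now choose our constants, all of which depend only on $r$ and $n$. Let $\epsilon$ be given by Theorem \ref{LS}, and $\delta$ by Lemma \ref{few small} applied with $\eta=\epsilon/2$. Let $A$ be such that, for $|S|>A$, the conclusions of these two statements hold, as well as the inequality
\begin{equation}\label{choice A}
2\left(b\,|\Out(S)|^b\right)^r\leq|S|^{\epsilon/4}.
\end{equation}
Decreasing $\delta$, which does not affect Lemma \ref{few small}, we assume that $A^\delta\leq2$. Let $R$ be given by Lemma \ref{choice R} with $B=A^2$. Finally, let $m$ be an integer such that $m\epsilon/4\geq2d+2$.

Let $H$ be a finite group generated by $r$ elements, and set $K=H^n$. Every generating $r$-tuple of $H$ defines a surjective homomorphism $F\to H$. This homomorphism maps $F^n$ onto $K$. It also maps $N$ into $K$, because $H/K$ is finite of exponent dividing $n$. It thus maps $N$ onto $K$. In particular, $|H:K|\leq b$ and $K$ is generated by $d$ elements.

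Let us choose a transversal $\Theta$ of $K$ in $H$ which contains $1$. Let $\g^{(1)},\ldots,\g^{(m)}$ be independent uniform generating $r$-tuples of $H$, and set
\begin{equation}\label{def Y}
Y=\left\{u(\g^{(i)})^h : u\in R,\ 1\leq i\leq m,\ h\in\Theta\right\}\subset K.
\end{equation}

\begin{proposition}\label{random}
With probability at least $\frac34$, the group $K$ and the set $Y$ satisfy the two assumptions of Proposition \ref{criterion}.
\end{proposition}

\begin{proof}
The first assumption always holds, by the first property in Lemma \ref{choice R}. Let us turn to the second. Consider $T\in\T(K)$ and write $S=S_T$.

Suppose that $|S|\leq A$. Then $K/T$ is a non-trivial quotient of $N$ of order at most $A^2$. By the second property in Lemma \ref{choice R}, some $u(\g^{(1)})$ with $u\in R$ is non-trivial in $K/T$. It acts non-trivially on $S$, and its group of fixed points has index at least $2\geq|S|^\delta$.

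Suppose now that $|S|>A$. The group $H$ acts by conjugation on $\T(K)$, and $K$ acts trivially. Let $T_1,\ldots,T_k$ be the orbit of $T$, so that $k\leq b$. By Lemma \ref{product}, $H$ acts by automorphisms on
\[M=S_{T_1}\times\cdots\times S_{T_k}\simeq S^k,\]
and it permutes the factors transitively. Let $L$ be the image of $H$ in $\Aut(M)$. It contains $M$, which is its unique minimal normal subgroup. The image of $K$ has index at most $b$ in $L$ and lies in $\prod_j\Aut(S_{T_j})$, so that
\[|L:M|\leq b\,|\Out(S)|^b.\]
Let $\mathcal B$ be the set of elements of $\prod_j\Aut(S_{T_j})$ of which no component is $\delta$-large. By Lemma \ref{few small}, $|\mathcal B|\leq|S|^{k\epsilon/2}$. By Theorem \ref{LS}, at most $|L|\,|S|^{-k\epsilon/2}$ elements of $L$ have their $n$-th power in $\mathcal B$.

By the lemma of Gasch\"utz, the image of $\g^{(i)}$ in $L$ is a uniform generating $r$-tuple. Theorem \ref{DL} and \eqref{choice A} thus yield
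\[\P\left(\mbox{the image of }(g^{(i)}_1)^n\mbox{ lies in }\mathcal B\right)\leq\frac{|L|^r\,|S|^{-k\epsilon/2}}{\frac12|M|^r}=2\,|L:M|^r\,|S|^{-k\epsilon/2}\leq|S|^{-\epsilon/4}.\]
Outside this event, $(g^{(i)}_1)^n$ is $\delta$-large on one of the groups $S_{T_j}$. Its conjugate by a suitable element of $\Theta$ is then $\delta$-large on $S_T$, and it belongs to $Y$ because $x_1^n\in R$. By independence, the second assumption fails at $T$ with probability at most $|S|^{-m\epsilon/4}$.

Each $T$ such that $S_T\simeq S$ is the kernel of a homomorphism from $K$ to $\Aut(S)$. There are thus at most $|S|^{2d}$ of them. Summing over the isomorphism classes of simple groups, we find that the probability of failure is at most
\[\sum_S|S|^{2d-m\epsilon/4}\leq2\sum_{j\geq60}\frac{1}{j^2}<\frac14,\]
as announced.
\end{proof}

\subsection{The inequality for finite groups}

\begin{proof}[Proof of Proposition \ref{finite}]
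We take the set $R$ chosen above. Conditionally on the subgroup $H$ which it generates, $\g$ is a uniform generating $r$-tuple of $H$. It is therefore enough to prove \eqref{finite ineq} for a uniform generating tuple $\g$ of a fixed group $H$, with a constant which does not depend on $H$. Set $\eta=\sum_{u\in R}\E[\ell(u(\g))]$.

The sum of the numbers $\ell(u(\g^{(i)}))$, over $u\in R$ and $i\leq m$, has expectation $m\eta$. It is thus at most $2m\eta$ with probability at least $\frac12$. By Proposition \ref{random}, there exists a realisation of the set $Y$ defined by \eqref{def Y} to which Proposition \ref{criterion} applies, and whose elements all have length at most $2m\eta$. Since $|Y|\leq bm|R|$, we obtain a constant $C_1$, which depends only on $r$ and $n$, such that
\[\ell(k)\leq C_1\eta\qquad\mbox{for all }k\in(H^n)'.\]
Finally, by Lemma \ref{choice R}, we can write $w=w'u_1^{\pm1}\cdots u_q^{\pm1}$ with $w'\in N'$ and $u_1,\ldots,u_q\in R$. As $w'(\g)$ always belongs to $(H^n)'$, we have $\E[\ell(w(\g))]\leq(C_1+q)\eta$.
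\end{proof}

\section{Compact groups}\label{sec compact}

We now pass from finite groups to compact groups. The semisimple part of the identity component cannot be approximated by finite subgroups. We shall prove instead that it acts almost trivially in any representation in which random $n$-th powers do.

Let $G$ be a closed subgroup of the unitary group of a finite-dimensional Hilbert space $V$. We endow $G$ with the continuous length
\[\ell(g)=\sqrt{\tr\left((g-1)^*(g-1)\right)}=\sqrt{2-2\,\Re\,\tr(g)}\leq2.\]
Let $S$ be the derived subgroup of the identity component of $G$. It is a closed, connected, semisimple normal subgroup of $G$.

\subsection{The Weyl density on a coset}
Assume that $S$ is non-trivial. Choose a maximal torus $T$ of $S$ and a system of positive roots. Let $W$ be the Weyl group, $\rho$ the half-sum of the positive roots, and $\mathfrak n$ the sum of the positive root spaces.

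Each coset of $S$ in $G$ contains an element $x$ which normalises $T$ and preserves the set of positive roots. Let $T_x$ be the identity component of the centraliser of $x$ in $T$. The Weyl integration formula for a coset (see \cite[Section 3.15]{DK} and \cite{Wendt}) states that, for every continuous central function $\varphi$ on $G$,
\begin{equation}\label{weyl}
\int_S\varphi(xs)\,ds=\int_{T_x}\varphi(xt)J(t)\,dt,
\end{equation}
where $J$ is the probability density proportional to $|D|^2$, and $D(t)=\det(1-\Ad(xt)|_{\mathfrak n})$.

\begin{lemma}\label{fourier}
For every non-trivial character $\gamma$ of $T_x$, we have $\left|\int_{T_x}\gamma(t)J(t)\,dt\right|\leq\frac12$.
\end{lemma}

\begin{proof}
The function $D(t)$ is the alternating sum of the traces of $xt$ on the exterior powers of $\mathfrak n$, and hence on the homology spaces of the Lie algebra $\mathfrak n$. By Kostant's theorem \cite{Ko61}, this homology is the direct sum of lines with the pairwise distinct weights $\rho-\nu$, for $\nu\in W\rho$. The element $x$ fixes $\rho$ and permutes these lines. Denoting by $O$ the set of elements of $W\rho$ fixed by $x$, we find
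\[D=\sum_{\nu\in O}c_\nu\,e^{\rho-\nu},\qquad|c_\nu|=1.\]
Linear forms on the Lie algebra of $T_x$ can be identified with the linear forms on that of $T$ which are fixed by $x$. The characters which occur in this sum are thus pairwise distinct on $T_x$, and $J=|D|^2/|O|$. Writing $\gamma$ additively, we see that the modulus of the integral is at most
\[\frac{1}{|O|}\,\#\{\nu\in O:\nu-\gamma\in O\}.\]
All the elements of $O$ have the same norm for the Killing form, so that $\nu-\gamma\in O$ implies $\langle\nu,\gamma\rangle=\frac12\langle\gamma,\gamma\rangle>0$. Since $-\rho\in W\rho$, we have $O=-O$, and at most one half of the elements of $O$ satisfy this inequality.
\end{proof}

\subsection{The semisimple part}

\begin{proposition}\label{semisimple}
If $g$ is distributed according to the Haar measure on $G$, then
\[\max_{s\in S}\ell(s)\leq4\,\E\left[\ell(g^n)^2\right]^{1/2}.\]
\end{proposition}

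\begin{proof}
We may assume that $S$ is non-trivial. It suffices to prove the inequality when $g$ is uniform in a coset $xS$, with $x$ as above. Let $z$ be the dimension of the space of vectors fixed by $T_x$, divided by $\dim V$.

For $t\in T_x$, we have $(xt)^n=x^nt^n$. The unitary operator $x^n$ preserves each weight space of $T_x$ in $V$, and its trace on this space is at most the dimension in modulus. The $n$-th power of a non-trivial character of $T_x$ is non-trivial. Thus, \eqref{weyl} and Lemma \ref{fourier} give $|\E[\tr(g^n)]|\leq z+\frac12(1-z)$, whence
\begin{equation}\label{one minus z}
\E\left[\ell(g^n)^2\right]\geq1-z.
\end{equation}

Let $X$ be the element of the Lie algebra of $T$ on which each simple root takes the value $2i\pi/h$, where $h$ is the Coxeter number of the simple factor to which this root belongs. It is fixed by $x$, so that $c=\exp X$ belongs to $T_x$ and $\ell(c)\leq2\sqrt{1-z}$. By another theorem of Kostant \cite[Section 8]{Ko59}, $c$ is conjugate in $S$ to an element $c'$ of the normaliser of $T$ which represents a Coxeter element of $W$.

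We finish with an argument of Got\^o \cite{Goto}. A Coxeter element fixes no non-zero vector, so that $t\mapsto[t,c']$ maps $T$ onto $T$. Every element of $S$ is conjugate to an element of $T$, and has therefore length at most $2\ell(c)\leq4\sqrt{1-z}$. Together with \eqref{one minus z}, this proves the result.
\end{proof}

\subsection{Proof of the first main result}

\begin{proof}[Proof of Theorem \ref{main}]
Let $R$ and $C$ be given by Proposition \ref{finite}. The left-hand side of \eqref{main ineq} is an affine function of $\tau$, and its right-hand side is continuous and concave. It is thus enough to treat the case of a word trace $\tau=\tau_{G,\pi}$. Replacing $G$ by $\pi(G)$, we are in the setting of this section.

Set $\bar G=G/S$ and $\bar\ell(gS)=\min_{s\in S}\ell(gs)$. This is a continuous length on $\bar G$, and
\[\bar\ell(gS)\leq\ell(g)\leq\bar\ell(gS)+\max_{s\in S}\ell(s).\]
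The identity component of $\bar G$ is a torus $Z$. There exists a finite subgroup $E$ of $\bar G$ such that $\bar G=EZ$ (see \cite[Chapter 6]{HM}). Let $Z_j$ be the group of elements of $Z$ whose order divides $j$, which is finite and normal in $\bar G$. The uniform measures on the finite groups $EZ_j$ converge weakly to the Haar measure of $\bar G$ as $j$ tends to infinity. Hence, \eqref{finite ineq} holds for $\bar G$ and $\bar\ell$.

Using Proposition \ref{semisimple}, and the fact that $x_1^n\in R$, we obtain
\begin{align*}
1-\Re\,\tau(w)=\tfrac12\,\E\left[\ell(w(\g))^2\right]&\leq\E[\ell(w(\g))]\\
&\leq C\sum_{u\in R}\E[\ell(u(\g))]+4\,\E\left[\ell(g_1^n)^2\right]^{1/2}\\
&\leq(C+4)\sum_{u\in R}\sqrt{2-2\,\Re\,\tau(u)},
\end{align*}
and the theorem is proved.
\end{proof}

\part{The free group of infinite rank}

In this part, we write $F=F_\infty$. Having infinitely many generators allows us to average over them, as in the proof of de Finetti's theorem. Let us mention that there is no ambiguity in the notion of an invariant trace: on each finitely generated subgroup, an automorphism of $F$ agrees with a finite product of Nielsen moves.

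\section{Invariant traces and the commutator}\label{sec infinite}

\subsection{Second main result}
By a \emph{mixture} of elements of $\Pos_\infty$, we mean the barycentre of a probability measure carried by these elements.

\begin{theorem}\label{second}
1. Every $\tau\in\Pos_\infty$ can be written as $\tau=t\tau_1+(1-t)\tau_0$, where $t\in[0,1]$, $\tau_1$ is a mixture of word traces of irreducible representations, and $\tau_0\in\Pos_\infty$ satisfies $\tau_0([x_1,x_2])=0$.

2. The extreme points $\tau$ of $\Pos_\infty$ such that $\tau([x_1,x_2])\neq0$ are exactly the word traces $\tau_{G,\pi}$ with $\pi$ irreducible. For these, $\tau([x_1,x_2])=(\dim\pi)^{-2}$.
\end{theorem}

The last equality is the classical formula of Frobenius. The proof of the theorem rests on the central decomposition of a trace, which we now recall (see \cite{Thoma,BH}).

The traces on $F$ form a metrisable Choquet simplex. Its extreme points, called \emph{characters}, are the traces whose von Neumann algebra is a factor. Thus, each $\tau\in\Pos_\infty$ is the barycentre of a unique probability measure $\mu$ on the set of characters, and this measure is invariant under $\Aut(F)$ by uniqueness. Let $\mathcal M$ be the von Neumann algebra associated with $\tau$. Its centre is $L^\infty(\mu)$, and the conditional expectation $\mathsf E$ onto the centre sends $g\in F$ to the function $\chi\mapsto\chi(g)$. The automorphisms of $F$ extend to automorphisms of $\mathcal M$ which preserve $\tau$ and commute with $\mathsf E$.

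\subsection{Finite-dimensional traces}
For $k\geq1$, let $X_k$ be the compact set of the traces $\tr\circ\sigma$, where $\sigma$ is a homomorphism from $F$ to $\U(k)$.

\begin{lemma}\label{de finetti}
The barycentre of an $\Aut(F)$-invariant probability measure $\mu$ on $X_k$ is a mixture of word traces of closed subgroups of $\U(k)$. If $\mu$ is carried by characters, these subgroups can be taken to be irreducible.
\end{lemma}

\begin{proof}
A finite-dimensional unitary representation is determined up to conjugation by its trace. Hence, $X_k$ is the quotient of $\U(k)^\N$ by simultaneous conjugation, and $\mu$ has a unique lift which is invariant by conjugation. By uniqueness, this lift is invariant under $\Aut(F)$.

Let $(g_j)_{j\geq1}$ be a random sequence with this distribution. It is exchangeable. By de Finetti's theorem, its empirical measures converge almost surely to a random measure $\nu$, conditionally on which the $g_j$ are independent with distribution $\nu$. Replacing $g_1$ by $g_1g_2$ changes neither $\nu$ nor the distribution of the sequence. It follows that $\nu*\nu=\nu$ almost surely. By the theorem of Kawada and It\^o \cite{KI}, $\nu$ is the Haar measure of a closed subgroup $G_\nu$ of $\U(k)$. The barycentre of $\mu$ is the expectation of the word trace of $G_\nu$. Finally, $G_\nu$ contains all the $g_j$, so that it is irreducible as soon as they generate an irreducible group.
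\end{proof}

\subsection{Averaging over the generators}
Let us fix $\tau\in\Pos_\infty$ and use the notation introduced above. Under $\mu$, the sequence $(\chi(x_j))_{j\geq1}$ is exchangeable and bounded, so that the limit
\[c(\chi)=\lim_{m\to\infty}\frac1m\sum_{j=1}^m|\chi(x_j)|^2\]
exists almost surely.

\begin{proposition}\label{averaging}
We have $\tau([x_1,x_2])=\int c\,d\mu$. Moreover, for $\mu$-almost every $\chi$ and all $g,h\in F$,
\begin{equation}\label{schur}
\lim_{m\to\infty}\frac1m\sum_{j=1}^m\chi(gx_j)\overline{\chi(hx_j)}=c(\chi)\,\chi(gh^{-1}).
\end{equation}
\end{proposition}

\begin{proof}
Consider the two sequences of contractions of $\mathcal M$ defined by
\[a_j=x_jx_1x_j^{-1}\quad\mbox{and}\quad b_j=\mathsf E(x_j)^*x_j,\]
and let $(v_j)$ be either of them. Let $g,h\in F$. For $j$ larger than $1$ and than the indices of the letters of $g$ and $h$, let $v'_j$ be the image of $v_j$ by the automorphism $\alpha_j$ which sends $x_j$ to $gx_jh$ and fixes the other generators. For two distinct such indices $i$ and $j$, the automorphism $\alpha_i$ fixes $v_j$ and $v'_j$. Since it preserves $\tau$, the element $v_i-v'_i$ is orthogonal in $L^2(\mathcal M,\tau)$ to $v_j$ and to $v'_j$. The differences $v_j-v'_j$ are thus pairwise orthogonal, and
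\begin{equation}\label{cesaro}
\mbox{the Ces\`aro means of }(v_j-v'_j)\mbox{ tend to }0\mbox{ in }L^2(\mathcal M,\tau).
\end{equation}

Let us take $h=1$ in the case of $(a_j)$, and $h=g^{-1}$ in the case of $(b_j)$. In both cases, $v'_j=gv_jg^{-1}$. By \eqref{cesaro}, every weak limit point of the Ces\`aro means of $(v_j)$ is central, hence equal to its image by $\mathsf E$. Now $\mathsf E(a_j)=\mathsf E(x_1)$ and $\mathsf E(b_j)=|\mathsf E(x_j)|^2$. The means of $(a_j)$ and $(b_j)$ therefore converge weakly to $\mathsf E(x_1)$ and $c$ respectively.

For all $j\geq2$, we have $\tau([x_1,x_2])=\tau(x_1^{-1}a_j)$. Averaging over $j$, we find
\[\tau([x_1,x_2])=\tau(x_1^{-1}\mathsf E(x_1))=\int|\chi(x_1)|^2\,d\mu(\chi)=\int c\,d\mu.\]

Let us apply \eqref{cesaro} once more, to $(b_j)$ and the substitution $x_j\mapsto hx_j$. It shows that the means of $\mathsf E(hx_j)^*hx_j$ converge weakly to $c$. Multiplying on the left by $gh^{-1}$ and applying $\mathsf E$, we obtain \eqref{schur} in the sense of weak convergence in $L^2(\mu)$. Apart from finitely many of them, the terms which are averaged in \eqref{schur} form a bounded exchangeable sequence, so that the convergence also holds almost surely.
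\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
1. Let $\chi$ be a character which satisfies \eqref{schur}, and endow $\C[F]$ with the semi-definite scalar product $\langle a,a'\rangle=\chi(aa'^*)$. By sesquilinearity, for all $a\in\C[F]$,
\[\lim_{m\to\infty}\frac1m\sum_{j=1}^m|\langle a,x_j^{-1}\rangle|^2=c(\chi)\langle a,a\rangle.\]
Each $x_j^{-1}$ is a unit vector. Summing this identity over an orthonormal family with $k$ elements and using Bessel's inequality, we find $k\,c(\chi)\leq1$. Thus, if $c(\chi)>0$, the Hilbert space of $\chi$ has finite dimension, and $\chi$ is the normalised trace of a finite-dimensional irreducible representation.

Let us now split $\mu$ into its restrictions to the finite-dimensional characters of each degree, and to the infinite-dimensional characters. All these measures are invariant. Lemma \ref{de finetti} applies to the former, and they contribute the term $t\tau_1$. The function $c$ vanishes almost everywhere for the latter, whose barycentre therefore vanishes on $[x_1,x_2]$ by Proposition \ref{averaging}. If $t=1$, we take for $\tau_0$ the regular trace.

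2. If $\tau$ is extreme and $\tau([x_1,x_2])\neq0$, then $t>0$ and $\tau=\tau_1$. A probability measure whose barycentre is an extreme point is a Dirac mass, so that $\tau$ is the word trace of an irreducible representation.

Conversely, let $\tau=\tau_{G,\pi}$ with $\pi$ irreducible. Almost surely, the elements $\pi(g_j)$ are dense in $\pi(G)$, so that $w\mapsto\tr\,\pi(w(\g))$ is a character. Its distribution is the measure $\mu$ associated with $\tau$, and it is ergodic under $\Aut(F)$ by the Hewitt--Savage zero-one law. By uniqueness of the central decomposition, $\tau$ is extreme in $\Pos_\infty$. Finally, $\tau([x_1,x_2])=\E[|\tr\,\pi(g_1)|^2]=(\dim\pi)^{-2}$ by Proposition \ref{averaging} and Schur's orthogonality relations.
\end{proof}

\section{Invariant approximations}\label{sec equivariant}

Lemma \ref{de finetti} shows that, in infinite rank, the Haar measure is not an arbitrary choice in the definition of $\W_\infty$: it is imposed by the invariance under automorphisms. This allows us to restate Corollary \ref{strict} without any reference to compact groups. Following \cite{BGK}, we call \emph{characteristic random subgroup} of $F$ a random subgroup whose distribution is invariant under $\Aut(F)$.

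\begin{corollary}
Let $n\geq665$ be odd.\\
\indent 1. The trace $\1_{F^n}$ is not a pointwise limit of expected normalised traces of random finite-dimensional unitary representations of $F$ whose distributions are invariant under $\Aut(F)$.\\
\indent 2. The deterministic subgroup $F^n$ is not a limit in distribution of characteristic random subgroups which almost surely have finite index.
\end{corollary}

\begin{proof}
1. By Lemma \ref{de finetti}, applied conditionally on the dimension, each of these expected traces belongs to $\W_\infty$. This set is closed, and does not contain $\1_{F^n}$ by Corollary \ref{strict}.

2. Let $H$ be a characteristic random subgroup of finite index, and $\chi_H$ the normalised trace of the permutation representation on $F/H$. The distribution of $\chi_H$ is invariant under $\Aut(F)$. Since that of $H$ is invariant by conjugation, we have $\E[\chi_H(w)]=\P(w\in H)$ for all $w\in F$. By Lemma \ref{de finetti}, the function $w\mapsto\P(w\in H)$ belongs to $\W_\infty$. If a sequence of such subgroups converged to $F^n$, the corresponding functions would converge to $\1_{F^n}$, which contradicts Corollary \ref{strict}.
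\end{proof}

\end{document}
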